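# The quantum Hikita conjecture for all quiver gauge theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary quiver gauge theory, we prove that the module of graded traces on the quantized Coulomb branch is the Calabi–Yau specialization of the quasimap quantum module of the Nakajima variety. This holds in cohomology and in K-theory, with no assumption on the quiver or on torus fixed points. For good theories we deduce the conjecture of Kamnitzer, McBreen and Proudfoot in its Gromov–Witten form.

## 1. Introduction

The quantum Hikita conjecture [KMP] predicts that curve counting on a Higgs branch is determined by traces on the quantized Coulomb branch. The best previous results are the following.

* It was proved for hypertoric varieties and Springer resolutions in [KMP], and for minimal nilpotent orbits in [CHY].
* Z. Zhou [Z] described quantum $q$-difference modules through an abelianized "virtual" Coulomb branch, assuming isolated fixed points. He related this to [KMP] in the abelian case.
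* Dinkins, Karpov and Krylov [DKK, Conjecture 1.3] proposed a quasimap refinement for all quivers. They proved it for ADE quivers with minuscule framings and for the Jordan quiver. Their method needs isolated fixed points, and they leave the K-theoretic version open. Related Coulomb branch modules are constructed in [BT].
* The classical limit is the Hikita–Nakajima conjecture. For arbitrary quivers in cohomology, [VV] construct a surjective comparison map and report a recently proposed proof of the remaining dimension bound. In K-theory the ADE case is treated in [DK]. We do not use these results.

### Setting

Take a finite quiver with vertex set $I$, allowing loops and multiple arrows. Take $v\in\mathbb Z_{>0}^I$ and $w\in\mathbb Z_{\ge0}^I$, and put $V_i=\mathbb C^{v_i}$ and
$$G=\prod_i GL(V_i),\qquad N=\bigoplus_{i\to j}\mathrm{Hom}(V_i,V_j)\oplus\bigoplus_i\mathrm{Hom}(\mathbb C^{w_i},V_i).$$
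Let $F$ be the torus scaling each arrow and each framing line, and let $\mathsf T=F\times\mathbb C^\times_\hbar$. Write $T^*N=N\oplus\hbar^{-1}N^*$, with moment map $\mu:T^*N\to\hbar^{-1}\mathfrak g$.

Fix $\theta\in\mathbb Z^I$ with $\theta(u)\ne0$ for $0<u\le v$, and let $X=\mu^{-1}(0)^{ss}/G$. Any generic stability condition can be perturbed to such a $\theta$ without changing $X$.

We treat cohomology and K-theory together, with complex coefficients. Let $\Bbbk$, $R$ and $H$ be the $\mathsf T$-equivariant theories of a point, of $BG$ and of $X$. Put
$$\Sigma=\{\beta=\pm u:\ 0<u\le v,\ \theta(\beta)>0\},\qquad \Gamma=\mathbb Z_{\geq 0}\Sigma,$$
$$O=\mathbb C[z^\beta:\beta\in\Gamma],\qquad O_{\rm reg}=O[(1-z^\beta)^{-1}:\beta\in\Sigma].$$
The symbol $[[z]]$ denotes completion at $z=0$.

Let $A=\bigoplus_{\beta\in\mathbb Z^I}A_\beta$ be the quantized Coulomb branch [BFN], homological or K-theoretic. Its module of graded traces is
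$$M=(A_0\otimes O)\big/\big\langle ab-z^\beta ba:\ \beta\in\Gamma,\ a\in A_\beta,\ b\in A_{-\beta}\big\rangle_O .$$
Write $\widehat M$ for its completion and $M_{\rm reg}=M\otimes_OO_{\rm reg}$. Recall that $R\subset A_0$.

Let $q$ be the weight rotating $\mathbb P^1$. In K-theory, $[q]$ will mean $[q^{\pm1}]$. For $\tau\in R$, let $V^\tau$ be the descendent vertex and $\widehat V^\tau=\Psi V^\tau$ the capped vertex, where $\Psi$ is the capping operator [Ok]. Define
$$\mathsf D_i(z^\beta a)=z^\beta(c_1(V_i)+q\beta_i)\,a\quad\text{or}\quad z^\beta q^{\beta_i}\det(V_i)\,a$$
in cohomology or K-theory respectively. With $q=\hbar$ these operators act on $M$. The quasimap quantum connection is $\nabla_i=\Psi\mathsf D_i\Psi^{-1}$. The Calabi–Yau specialization is $q=\hbar$, written $q=2\hbar$ in [DKK].

### Results

**Theorem A.** *In cohomology and in K-theory, there is a unique isomorphism of $\Bbbk[[z]]$-modules*
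$$\widehat M\ \xrightarrow{\ \sim\ }\ H[[z]],\qquad \tau\mapsto\widehat V^\tau|_{q=\hbar}\quad(\tau\in R).$$
*It intertwines $\mathsf D_i$ with $\nabla_i|_{q=\hbar}$.*

This proves the refined quantum Hikita conjecture of [DKK] and its K-theoretic analogue. At $z=0$ it gives the Hikita–Nakajima isomorphism $A_0/\sum_{\theta(\beta)>0}A_\beta A_{-\beta}\cong H$ for all quivers, in both theories.

**Theorem B.** *In cohomology:*

1. *We have $\widehat V^\tau\in H[q]\otimes O_{\rm reg}$, and Theorem A restricts to a graded isomorphism $M_{\rm reg}\cong H\otimes O_{\rm reg}$.*
2. *Suppose $\mu$ is flat. After multiplication by a unit $\prod_{\beta\in\Sigma}(1-z^\beta)^{k_\beta}$, with $k_\beta\in\mathbb Z$, this is an isomorphism onto the Gromov–Witten quantum D-module at $q=\hbar$.*
3. *If the theory is good, then $\mu$ is flat, all $k_\beta$ vanish, and $1\mapsto1$.*

Part 3 is the conjecture of [KMP] for quiver gauge theories, over the base $O_{\rm reg}$. They invert $1-z^\beta$ only for equivariant roots and Kähler roots, two sets predicted to coincide. Our $\Sigma$ contains both, and we do not prove that they coincide.

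Along the way we present the quantum module for arbitrary $q$ (Theorem 5). We also prove the wall-crossing theorem of [Z] for all quiver varieties, over the field of rational functions (Theorem 10).

### Method

We present the quantum module as a twisted cocenter of a shuffle bimodule, and map this onto $\widehat M$. We then construct enough traces to prove injectivity.

Shuffle algebras of this kind and their maps to Coulomb branches appear in [FT, JN, MW]. Descendents with denominators like ours appear in [AO]. Our traces are algebraic relatives of the sphere traces of [GO].

## 2. Notation and standard facts

Let $T\subset G$ be the diagonal torus, with Weyl group $W$, cocharacter lattice $\Lambda$, and Chern roots $x_s$, $s\in\Omega$. Each $\lambda\in\Lambda$ has a degree $\bar\lambda\in\mathbb Z^I$, and we write $\theta(\lambda)=\theta(\bar\lambda)$. A point is unstable if it has a limit as $t\to0$ under a conjugate of some $\lambda$ with $\theta(\lambda)<0$.

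Weights are written multiplicatively. Put $e(\chi)=c_1(\chi)$ in cohomology and $e(\chi)=1-\chi^{-1}$ in K-theory, and extend $e$ multiplicatively to virtual representations. In cohomology, $f(q^\lambda x)$ means $f(x+q\lambda)$. In K-theory, "polynomial" means Laurent polynomial. Let $\mathbb F=\operatorname{Frac}\Bbbk$.

We write $U^\lambda$, $U^{\lambda>0}$, etc. for the parts of $U$ on which $\lambda$ has the indicated weights. The groups $G_\lambda\subset P_\lambda$ have Lie algebras $\mathfrak g^\lambda\subset\mathfrak g^{\lambda\ge0}$. Let $R_\lambda$ be the ring of polynomials in $x$ over $\Bbbk$ invariant under the stabilizer $W_\lambda$.

Put $\mathsf P=N-\mathfrak g$. In sums and products over $\chi\in\mathsf P$, weights of $\mathfrak g$ have multiplicity $-1$. The theory is *good* if $\sum_{\chi\in\mathsf P}|\langle\chi,\lambda\rangle|\ge2$ for all $\lambda\ne0$.

A cocharacter $\pm1_S$ with $\emptyset\ne S\subset\Omega$ is called *elementary*. The character $\theta$ is nonzero on each of these. Every $\lambda$ is the sum of its *layers*, which are the nonzero cocharacters among $1_{\{\lambda\ge k\}}$ and $-1_{\{\lambda\le-k\}}$ for $k\ge1$.

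The nonzero $T$-weights of $T^*N\oplus\mathfrak g$ are edge vectors of a graph on $\Omega\cup\{\infty\}$. This has two consequences.

* **Sign property.** If $\lambda'$ is a layer of $\lambda$ and $\chi$ is such a weight, then $\langle\chi,\lambda'\rangle$ is $0$ or the sign of $\langle\chi,\lambda\rangle$.
* The dual basis of any basis of such weights consists of elementary cocharacters.

We use three groups of standard facts.

**(F1) Quiver varieties** ([Na, §7], [MN]; see also [DK]). The fixed locus $X^{\mathsf T}$ is projective and has only even cohomology. The $\Bbbk$-module $H$ is free of rank $\mathsf b=\dim H^*(X)$, and its localized Poincaré pairing is nondegenerate. The Kirwan map $R\to H$ is onto. In cohomology, the equivariant cycle map from the Chow ring is an isomorphism.

Fix $\tau_1,\dots,\tau_{\mathsf b}\in R$ lifting a basis of $H$, homogeneous in cohomology.

**(F2) Coulomb branches** ([BFN, §§5–6], [We], [FT]). The algebra $A$ consists of $W$-invariant operators $\sum a_\lambda\partial^\lambda$ with rational coefficients. Here $\partial^\lambda f(x)=f(\hbar^{-\lambda}x)\partial^\lambda$, and $\partial^\lambda$ has degree $\bar\lambda$.

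It has a multiplicative filtration indexed by dominant cocharacters. Elements of $A_{\le\lambda}$ involve only conjugates of dominant cocharacters $\le\lambda$. Taking the coefficient of $\partial^\lambda$ gives
$$A_{\le\lambda}/A_{<\lambda}\cong R_\lambda m_\lambda,\qquad m_\lambda=\prod_{\chi\in\mathsf P}\ \prod_{0\le k<\langle\chi,\lambda\rangle}e(\hbar^{-k}\chi).$$
For elementary $\lambda$ one gets the dressed minuscule monopole operators
$$\mathsf M_\lambda(\varphi)=\sum_{w\in W/W_\lambda}w\big(\varphi\,e(\mathsf P^{\lambda>0})\,\partial^\lambda\big),\qquad\varphi\in R_\lambda .$$
In cohomology $A/\hbar A$ is commutative. This normalization differs from that of [BFN] by a shift of flavor parameters and conjugation by a product of Gamma functions.

**(F3) Capping** ([Ok, §7], [DKK, §4]). We expand vertices in $q^{-1}$. One has $\widehat V^\tau\in H[q][[z]]$ and $\Psi=1+O(z)$. In cohomology, $\Psi=1+O(q^{-1})$ is the fundamental solution built from two-pointed stable quasimaps, and $\widehat V$ preserves degrees.

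In particular, the $\widehat V^{\tau_j}$ form a basis of $H[q][[z]]$.

**Lemma 1.** *Let $\lambda$ be dominant, let $\lambda'$ be a layer of $\lambda$, and put $\lambda''=\lambda-\lambda'$. Then $A_{\le\lambda}=A_{\le\lambda'}A_{\le\lambda''}+A_{<\lambda}$. Hence $R$ and the $\mathsf M_\lambda(\varphi)$ generate $A$, and*
$$A_0=R+\sum_{\beta\in\Sigma}A_\beta A_{-\beta},\qquad \sum_{\beta\in\Sigma}A_\beta A_{-\beta}=\sum_{\theta(\beta)>0}A_\beta A_{-\beta}.$$

*Proof.* The sign property gives $m_{\lambda'}(x)\,m_{\lambda''}(\hbar^{-\lambda'}x)=m_\lambda$. The ring $R_{\lambda'}R_{\lambda''}$ contains the power sums of each level set of $\lambda$, so it equals $R_\lambda$. The shift by $\hbar^{-\lambda'}$ preserves $R_{\lambda'}$ and $R_\lambda$. This proves the first claim.

The rest follows by induction, because any $\lambda\neq 0$ with $\theta(\lambda)\ge0$ has a $\theta$-positive layer. ∎

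## 3. The kernel of the Kirwan map

For $\lambda\in\Lambda$ and a $W_\lambda$-invariant rational function $\varphi$, put
$$\zeta_\lambda=e(\mathsf P^{\lambda<0}+\hbar\mathsf P^{\lambda>0}),\qquad \operatorname{Ind}_\lambda\varphi=\sum_{w\in W/W_\lambda}w(\varphi\zeta_\lambda).$$
Let $\mathcal B=\sum_\lambda\operatorname{Ind}_\lambda R_\lambda$, which contains $R$. Let $\mathcal B_\lambda$ be the $R_\lambda$-module defined in the same way for the pair $(G_\lambda,N^\lambda)$.

Induction is transitive: $\operatorname{Ind}_\lambda\operatorname{Ind}^{G_\lambda}_\nu=\operatorname{Ind}_{n\lambda+\nu}$ for $n\gg0$. So $\operatorname{Ind}_\lambda\mathcal B_\lambda\subset\mathcal B$. Define
$$\mathcal I=\sum_{\lambda\text{ elementary},\ \theta(\lambda)>0}\operatorname{Ind}_{-\lambda}\mathcal B_\lambda .$$
By the sign property, $\operatorname{Ind}_\nu$ factors through induction along any layer of $\nu$. Hence
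$$\operatorname{Ind}_\nu\mathcal B_\nu\subset\mathcal I\quad\text{if some layer of $\nu$ is $\theta$-negative.}\tag{1}$$

**Lemma 2.** *Let $\varphi\in R_\nu$, and let $f$ be the sum of $w(\varphi\zeta_\nu)$ over one $W_\lambda$-orbit in $W/W_\nu$. The expansion of $f(t^\lambda x)$ at $t=\infty$ has coefficients in $\mathcal B_\lambda$. In particular this holds for every $f\in\mathcal B$.*

*Proof.* We may assume the orbit contains $1$. Write $\zeta_\nu=\zeta_\nu^{G_\lambda}\zeta'$, where $\zeta'$ collects the weights that pair nontrivially with $\lambda$. The substitution fixes $\zeta_\nu^{G_\lambda}$. The coefficients of $(\varphi\zeta')(t^\lambda x)$ are $(W_\lambda\cap W_\nu)$-invariant polynomials. Applying $\operatorname{Ind}_\nu^{G_\lambda}$ to them gives the coefficients of $f(t^\lambda x)$. ∎

Let $\widetilde N=T^*N\oplus\hbar\mathfrak g$ be the representation space of the tripled quiver. Let $J\subset R$ be the kernel of restriction to $\widetilde N^{ss}$. The proper map $\pi_\lambda:G\times_{P_\lambda}\widetilde N^{\lambda\ge0}\to\widetilde N$ induces
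$$\pi_{\lambda*}:R_\lambda\to R,\qquad\psi\mapsto\sum_{w\in W/W_\lambda}w(\psi\,\varepsilon_\lambda),\qquad \varepsilon_\lambda=e(\widetilde N^{\lambda<0}-\mathfrak g^{\lambda<0}).$$
Its image lies in $J$ if $\theta(\lambda)<0$. Put $\Delta=e(\hbar\mathfrak g)$ and $\Delta_\lambda=e(\hbar\mathfrak g^\lambda)$. Comparing factors gives a unit $u_\lambda\in R_\lambda$ with
$$\Delta\zeta_\lambda=u_\lambda\Delta_\lambda\varepsilon_\lambda,\qquad\text{so}\qquad\Delta\operatorname{Ind}_\lambda\varphi=\pi_{\lambda*}(u_\lambda\Delta_\lambda\varphi).\tag{2}$$
Thus $\Delta\mathcal B\subset R$ and $\Delta\mathcal I\subset J$.

We use the Harder–Narasimhan stratification of $\widetilde N$ [Re], regarding the framing as an extra vertex of dimension one. Order the strata $\mathcal S_0=\widetilde N^{ss},\mathcal S_1,\dots$ so that each $U_k=\mathcal S_0\cup\dots\cup\mathcal S_k$ is open. For each $k>0$ there is a $\lambda$ with $\theta(\lambda)<0$ such that:

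* $\pi_\lambda$ has image $\overline{\mathcal S_k}$ and is an isomorphism over $\mathcal S_k$;
* $\mathcal S_k=G\times_{P_\lambda}(\widetilde N^{\lambda\ge0})^\circ$, where $\circ$ means that the graded pieces are semistable.

Let $Z=\mu^{-1}(0)\subset T^*N\subset \widetilde N$. Let $\mathcal H$ be its $(G\times\mathsf T)$-equivariant Chow group, or its Grothendieck group of equivariant coherent sheaves. Let $i_*:\mathcal H\to R$ be the pushforward to $T^*N$.

**Lemma 3.** *We have $\Delta\mathcal B\subset i_*\mathcal H$. For $\xi\in\mathcal H$, $i_*\xi\in J$ if and only if $\xi|_X=0$.*

*Proof.* Recall the Hall induction $\operatorname{ind}_\lambda$ of Schiffmann–Vasserot and Yang–Zhao. Pull a class $\eta$ on $Z^\lambda$ back to $Z^\lambda\times(T^*N)^{\lambda>0}$. Apply the refined Gysin map for the section $\mu$ of $\hbar^{-1}\mathfrak g^{\lambda>0}$. Then push forward along $G\times_{P_\lambda}Z^{\lambda\ge0}\to Z$.

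Since $(\hbar^{-1}\mathfrak g^{\lambda>0})^*=\hbar\mathfrak g^{\lambda<0}$, we get
$$i_*\operatorname{ind}_\lambda\eta=\pi_{\lambda*}(\text{unit}\cdot i_*\eta).$$
Also $i_*[Z^\lambda]^{vir}=e(\hbar^{-1}\mathfrak g^\lambda)$ is a unit times $\Delta_\lambda$. The first claim now follows from (2).

Suppose $\xi|_X=0$. Consider an unstable stratum with cocharacter $\lambda$. At a point of $(Z^\lambda)^\circ$, the map $d\mu:(T^*N)^{\lambda>0}\to\mathfrak g^{\lambda>0}$ is onto. Indeed, its cokernel is dual to the space of homomorphisms from earlier to later Harder–Narasimhan factors, which is zero.

Solving $\mu=0$ one $\lambda$-weight at a time shows that $(Z^{\lambda\ge0})^\circ\to(Z^\lambda)^\circ$ is an iterated affine bundle, cut out transversally. Classes on $(Z^\lambda)^\circ$ extend to $Z^\lambda$. So every class on $Z\cap U_k$ supported on $\mathcal S_k$ is the restriction of some $\operatorname{ind}_\lambda\eta$. By induction on $k$, $\xi$ is a sum of such classes with $\theta(\lambda)<0$. Hence $i_*\xi\in J$.

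Conversely, suppose $i_*\xi\in J$. Then the pushforward of $\xi|_X$ to $(T^*N)^{ss}/G$ vanishes. This variety has projective $\mathsf T$-fixed locus, so $\xi|_X$ pairs to zero with all tautological classes. By (F1) it is zero. ∎

For $\tau\in\mathcal B$ choose $\xi$ with $i_*\xi=e(\hbar^{-1}\mathfrak g)\tau$, and set $\kappa(\tau)=\xi|_X$. By Lemma 3 this defines a map $\kappa:\mathcal B\to H$ extending the Kirwan map, and $\kappa(\tau)=0$ exactly when $\Delta\tau\in J$.

**Proposition 4.** *The kernel of $\kappa$ is $\mathcal I$. Thus $\mathcal B/\mathcal I\cong H$.*

*Proof.* We know $\mathcal I\subset\ker\kappa$. Suppose $\tau\in\mathcal B$ and $\Delta\tau$ vanishes on $U_{k-1}$, with $k\geq 1$. It suffices to subtract an element of $\mathcal I$ so that it vanishes on $U_k$. After the last stratum we then have $\Delta\tau=0$ in $R$.

On $U_k$, the class $\Delta\tau$ is the pushforward of a class $\eta$ on $\mathcal S_k$. View $\eta$ as a $(G_\lambda\times\mathsf T)$-equivariant class on $(\widetilde N^\lambda)^\circ$. There $\Delta\tau$ restricts to $\eta$ times the Euler class of the normal bundle, whose K-class is $\widetilde N^{\lambda<0}-\mathfrak g^{\lambda<0}$.

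The central subgroup $\lambda(\mathbb C^\times)\subset G_\lambda$ acts trivially on $\widetilde N^\lambda$. So the substitution $x\mapsto t^\lambda x$ is defined on equivariant classes, and it turns $\eta$ into a polynomial $\eta(t)$. As in the Atiyah–Bott lemma, it makes the Euler class invertible as a Laurent series in $t^{-1}$. Therefore $\eta(t)$ is the coefficientwise restriction of
$$(\Delta\tau/\varepsilon_\lambda)(t^\lambda x)=\Delta_\lambda\cdot(u_\lambda\tau/\zeta_\lambda)(t^\lambda x).$$
By Lemma 2, all coefficients of this series lie in $\Delta_\lambda\mathcal B_\lambda$.

We recover $\eta$ as $\eta(0)$ in cohomology and as $\eta(1)$ in K-theory, so it is a finite sum of coefficients. Hence $\eta$ is the restriction of $u_\lambda\Delta_\lambda\varphi$ for some $\varphi\in\mathcal B_\lambda$. By (2), $\Delta(\tau-\operatorname{Ind}_\lambda\varphi)$ vanishes on $U_k$. By (1), $\operatorname{Ind}_\lambda\varphi\in\mathcal I$. ∎

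## 4. The quantum module as a twisted cocenter

For $D\in\mathbb Z$ define $(y)_D$ by $(y)_0=1$ and $(y)_{D+1}=(y)_D\,e(q^Dy)$. For $d\in\Lambda$ put
$$c_d=\prod_{\chi\in\mathsf P}\frac{(\hbar\chi)_{\langle\chi,d\rangle}}{(q\chi)_{\langle\chi,d\rangle}} .$$
The factors not involving $q$ make up exactly $\zeta_d$, so $c_d/\zeta_d\in R_d((q^{-1}))$. Directly from the definition,
$$c_{d+\lambda}(x)=c_d(x)\,c_\lambda(q^dx),\qquad c_\lambda(x)\,\zeta_{-\lambda}(q^\lambda x)=\zeta_\lambda(x)\quad(\lambda\text{ elementary}).\tag{3}$$

The usual localization formula for the vertex reads
$$V^\tau=\sum_{d\in\Lambda/W}z^{\bar d}\ \kappa\Big(\sum_{d'\in Wd}c_{d'}\,\tau(q^{d'}x)\Big),\tag{4}$$
with $\kappa$ applied coefficientwise in $q^{-1}$. Here $z^\beta$ absorbs the standard factor $(-1)^{\langle\det N,\beta\rangle}$, or $(-\hbar^{1/2}q^{-1/2})^{\langle\det N,\beta\rangle}$ in K-theory.

To see this, note that the $\mathbb C^\times_q$-fixed quasimaps of splitting type $d$ form $(Z^{d\ge0})^{ss}/P_d$. The fixed part of the obstruction theory presents this as the zero locus of the section $\mu$ of $\hbar^{-1}\mathfrak g^{d\ge0}$. So its virtual pushforward to $X$ is the Hall induction of Lemma 3, which contributes $\zeta_d$. The moving part and the symmetrizing twist contribute the remaining factors of $c_d$.

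By Lemma 2, formula (4) makes sense for all $\tau\in\mathcal B$, because the inner sum has coefficients in $\operatorname{Ind}_d\mathcal B_d$. By (1), only those $d$ whose layers are all $\theta$-positive contribute. These satisfy $\bar d\in\Gamma$, and there are finitely many in each degree.

Let $\mathcal C$ be the quotient of the $O[q]$-module $\mathcal B[q]\otimes O$ by the relations
$$\operatorname{Ind}_{-\lambda}\varphi=z^{\bar\lambda}\operatorname{Ind}_\lambda\big(\varphi(q^\lambda x)\big),\qquad \lambda\text{ elementary},\ \theta(\lambda)>0,\ \varphi\in\mathcal B_\lambda.\tag{5}$$

**Theorem 5.** *The map $\tau\mapsto\Psi V^\tau$ is an isomorphism from the completion $\widehat{\mathcal C}$ to $H[q][[z]]$.*

*Proof.* We first check that $V$ respects (5). Take $\varphi=\operatorname{Ind}_\nu^{G_\lambda}\psi$ with $\psi$ a polynomial. The two inductions in (5) are the sums, over $w\in W/(W_\lambda\cap W_\nu)$, of
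$$f_w^-=w\big(\psi\,\zeta_\nu^{G_\lambda}\zeta_{-\lambda}\big)\qquad\text{and}\qquad f_w^+=w\big(\psi(q^\lambda x)\,\zeta_\nu^{G_\lambda}\zeta_\lambda\big).$$
By (3),
$$c_{d+w\lambda}\,f_w^-(q^{d+w\lambda}x)=c_d\,f_w^+(q^dx).$$

Both vertices are sums over $W$-orbits of pairs $(d,w)$. By Lemma 2 and (1), $\kappa$ can be applied to each orbit sum, and it kills all but finitely many in each degree. The $W$-equivariant bijection $(d,w)\mapsto(d+w\lambda,w)$ now proves the relation.

At $z=0$ the relations (5) span $\mathcal I[q]$. By Proposition 4, the $\tau_j$ therefore generate $\widehat{\mathcal C}$ over $\Bbbk[q][[z]]$. By (F3), they map to a basis of $H[q][[z]]$. ∎

Formula (4) also shows that $\tau\mapsto\widehat V^\tau$ intertwines $\mathsf D_i$ on $R[q][[z]]$ with $\nabla_i$.

## 5. The map to the Coulomb branch

**Proposition 6.** *The inclusion $R\subset A_0$ extends to a $\Bbbk$-linear map $\Theta:\mathcal B\to A_0$. At $q=\hbar$ it sends the relations (5) to relations of $M$.*

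*Proof.* Add a vertex $\infty$ of dimension one, with Chern root $x_\infty$, and regard the framing as arrows from it. Let $\widehat\Omega=\Omega\cup\{\infty\}$, and let $\mathbf 1=1_{\widehat\Omega}$. For $S\subset\widehat\Omega$ put $V_S=\sum_{s\in S}x_s$, and put $V=V_{\widehat\Omega}$. For vertex-graded characters $B,B'$ define
$$\mathfrak g(B,B')=\sum_{i\in I}B_i^*B_i',\qquad \mathsf P(B,B')=\sum_{h:i\to j}t_hB_i^*B_j'-\mathfrak g(B,B'),$$
where $t_h$ is the flavor weight of the arrow $h$.

Given $\lambda\in\Lambda$, set $\lambda_\infty=0$. List the level sets $S_1,\dots,S_l\subset\widehat\Omega$ of $\lambda$ in increasing order, with $\infty\in S_m$. Then
$$\zeta_\lambda=e\Big(\sum_{j<k}\big(\mathsf P(V_{S_k},V_{S_j})+\hbar\,\mathsf P(V_{S_j},V_{S_k})\big)\Big)\Big|_{x_\infty=1}.$$
The ring $R_\lambda$ is spanned by products $\varphi=\prod_k\varphi_k(x_{S_k})$ not involving $x_\infty$. Define
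$$\Theta(\operatorname{Ind}_\lambda\varphi)=\prod_{k<m}\mathsf M_{1_{S_k}}(\varphi_k)\cdot\mathsf M_{-1_{\Omega\setminus S_m}}(\varphi_m)\cdot\prod_{k>m}\mathsf M_{1_{S_k}}\big(\varphi_k(\hbar^{-1}x)\big).\tag{6}$$
The factors are in increasing order of $k$, and $\mathsf M_0(\varphi)=\varphi$.

To show that $\Theta$ is well defined, we express each coefficient of (6) linearly through the function $\operatorname{Ind}_\lambda\varphi$. Put
$$E_k=\sum_{S}\varphi_k(x_S)\,e\big(\mathsf P(V-V_S,V_S)\big)\,\partial^{1_S},$$
summed over $S\subset\widehat\Omega$ with the same dimension vector as $S_k$. The Euler factors are invariant under simultaneous scaling of all variables. So (6) equals $E_1\cdots E_l\,\partial^{-\mathbf 1}$ at $x_\infty=1$.

The coefficient of $\partial^\nu$ in $E_1\cdots E_l$ is a sum over decompositions $\nu=\sum_k1_{S_k'}$. Put
$$B=\sum_s\sum_{0\le r<\nu_s}\hbar^{-r}x_s,\qquad B_k=\sum_{s\in S'_k}\hbar^{-\#\{j<k:\ s\in S'_j\}}x_s,$$
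so that $B=\sum B_k$. The shifts preceding $E_k$ replace $V$ by $V+(\hbar^{-1}-1)\sum_{j<k}B_j$. By sesquilinearity, the decomposition contributes
$$\prod_k\varphi_k(B_k)\cdot e\Big(\mathsf P(V-B,B)+\sum_{j<k}\big(\mathsf P(B_k,B_j)+\hbar\,\mathsf P(B_j,B_k)\big)\Big).$$

Now evaluate the polynomial $\Delta\operatorname{Ind}_\lambda\varphi$ at $B$. Its terms are indexed by ordered partitions $B=\sum B_k$. Their gauge factors are
$$e\Big(\hbar\sum_{j\ge k}\mathfrak g(B_j,B_k)-\sum_{j>k}\mathfrak g(B_j,B_k)\Big).$$
No denominator vanishes, because the elements of $B$ are distinct. The numerator is nonzero exactly when the block index increases strictly along each string $x_s,\hbar^{-1}x_s,\dots$. These partitions are precisely the decompositions of $\nu$ above. So the coefficient of $\partial^\nu$ is
$$e\big(\mathsf P(V-B,B)-\hbar\,\mathfrak g(B,B)\big)\cdot(\Delta\operatorname{Ind}_\lambda\varphi)(B).$$
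The trivial weights in the first factor cancel, and this factor depends only on $\nu$. Hence $\Theta$ is well defined.

Finally consider (5) for $\lambda=1_S$, with $\varphi$ induced from a product of polynomials. It moves an initial segment of unframed blocks to the end of the list and replaces their variables $x$ by $qx$. When $q=\hbar$, this cancels the substitution for $k>m$ in (6). So the relation becomes $ab=z^{\bar\lambda}ba$ with $a\in A_{\bar\lambda}$. The case $\lambda=-1_S$ is the inverse rotation. ∎

By Lemma 1, $R$ spans $M$ at $z=0$. Theorem 5 and Proposition 6 therefore give a surjection
$$H[[z]]\cong\widehat{\mathcal C}|_{q=\hbar}\twoheadrightarrow\widehat M,\qquad\widehat V^\tau|_{q=\hbar}\mapsto\tau,\tag{7}$$
which intertwines $\nabla_i$ with $\mathsf D_i$. For Theorem A, it remains to prove that the $\tau_j$ are linearly independent in $\widehat M$.

## 6. Enough traces

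The bare vertex can have poles at $q=\hbar$, so we construct traces directly. Call a divisor $\alpha=\hbar^n$, with $\alpha$ a root and $n\in\mathbb Z$, a *root divisor*.

**Lemma 7.** *Let $\sum a_\lambda\partial^\lambda\in A$. Then $a_\lambda$ is the product of*
$$\rho_\lambda=\prod_{\chi\in N}\prod_{0\le k<\langle\chi,\lambda\rangle}e(\hbar^{-k}\chi)$$
*and a function with poles only on root divisors. The poles of $a_\lambda$ are at most simple.*

*Proof.* The generators have the first property. Products retain it, because $\rho_{\lambda+\nu}$ divides $\rho_\lambda(x)\rho_\nu(\hbar^{-\lambda}x)$. The generators also map $R$ to $R$, and hence so does all of $A$.

Let $\mathcal O$ be the local ring of a root divisor. Define $\mathrm{ev}_\nu:R\to\mathcal O$ by $f\mapsto f(\hbar^{-\nu}x)$. At most one $\nu\ne\lambda$ has $\mathrm{ev}_\nu\equiv\mathrm{ev}_\lambda$ modulo the maximal ideal. It arises by exchanging two distinct coordinates. For this $\nu$ the two maps differ at first order, as one sees on the second power sum in cohomology and the first power sum in K-theory.

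Take a product of elements $f-\mathrm{ev}_\nu f$, one for each $\nu\neq\lambda$ in the support of the operator. We obtain $g\in\mathcal O\otimes R$ killed by all these $\mathrm{ev}_\nu$, with $\mathrm{ev}_\lambda g$ of valuation at most one. Then $a_\lambda\,\mathrm{ev}_\lambda g=\sum_\nu a_\nu\,\mathrm{ev}_\nu g\in\mathcal O$. ∎

Fix a homomorphism $\sigma:F\to T$. Let $G'$ be its centralizer, with roots $\Phi'$ and Weyl group $W'$. Let $N'\subset N$ be the subspace fixed by all $(\sigma(f),f)$. The symplectic quotient $X'$ of $T^*N'$ by $G'$ is again a quiver variety, and $X^F$ is a disjoint union of such varieties [MO, §2.3].

Since $F$ contains the scalars of $N$, some central cocharacter $\gamma_0$ of $G'$ has weight one on $N'$. In particular, the $T$-weights of $N'$ are nonzero and are not proportional to roots of $G'$.

For $\gamma\in\Lambda$, twist the action of $\mathbb C^\times_\hbar$ on $T^*N'$ by setting $t\star p=\gamma(t)\,t\cdot p$. Let $L_\gamma$ be the subspace of nonnegative weights. For a weight line $\chi$ of $N'$, it contains $\chi$ if $\langle\chi,\gamma\rangle\ge0$, and the dual line otherwise. Thus $2\gamma+\gamma_0$ is positive on $L_\gamma$. Consequently
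$$Y_\gamma=L_\gamma/\!/_\theta T$$
is a smooth projective toric variety, or is empty.

If $Y_\gamma\ne\emptyset$, then $\theta$ is a positive combination of a basis of weights of $L_\gamma$. Hence $\gamma$ is a sum of $\theta$-positive elementary cocharacters. So $\bar\gamma\in\Gamma$, and each degree contains finitely many such $\gamma$.

Let $y$ denote the nonequivariant Chern roots on $Y_\gamma$. Fix $\varpi\in\mathbb C[y]^{W'}$. For a function $f$ with at most double poles on root divisors and no other poles, put
$$I_\gamma(f)=(-1)^{\dim(L_\gamma\cap N'^*)}\int_{Y_\gamma}\varpi(y)\prod_{\alpha\in\Phi'}\alpha(y)\cdot f(\sigma\hbar^\gamma\exp y).$$
In cohomology the argument of $f$ is $\sigma+\hbar\gamma+y$. The product over $\Phi'$ cancels the poles at $y=0$, so the integrand lies in $\mathbb F[[y]]$. Define
$$\operatorname{Tr}_{\sigma,\varpi}:A_0\to\mathbb F[[z]],\qquad a\mapsto\sum_{\gamma\in\Lambda}z^{\bar\gamma}I_\gamma(a_0).$$

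**Proposition 8.** *For $a\in A_\beta$ and $b\in A_{-\beta}$, we have $\operatorname{Tr}_{\sigma,\varpi}(ab)=z^\beta\operatorname{Tr}_{\sigma,\varpi}(ba)$.*

*Proof.* Put $f_\lambda=a_\lambda(x)\,b_{-\lambda}(\hbar^{-\lambda}x)$. Then $(ab)_0=\sum f_\lambda(x)$ and $(ba)_0=\sum f_\lambda(\hbar^\lambda x)$. By Lemma 7, $f_\lambda$ has at most double poles. So it suffices to show
$$I_\gamma(f_\lambda)=I_{\gamma-\lambda}\big(f_\lambda(\hbar^\lambda x)\big).$$
The two integrands are the same power series $g(y)$.

Let $\mathcal X$ be the set of weight lines $\chi$ of $N'$ at which $L_\gamma$ and $L_{\gamma-\lambda}$ differ. With $k=\langle\chi,\gamma\rangle$, this means $0\le k<\langle\chi,\lambda\rangle$ or $\langle\chi,\lambda\rangle\le k<0$. In either case $e(\hbar^{-k}\chi)$ is a factor of $\rho_\lambda(x)\rho_{-\lambda}(\hbar^{-\lambda}x)$, and it becomes a unit times $\chi(y)$.

These linear forms are coprime to the roots of $G'$. So Lemma 7 gives $g=g'\prod_{\chi\in\mathcal X}\chi(y)$ with $g'\in\mathbb F[[y]]$.

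Let $L=L_\gamma\cap L_{\gamma-\lambda}$. In each of the two toric varieties, $\prod_{\mathcal X}\chi(y)$ is the class of $L/\!/_\theta T$, with one minus sign for each dual line removed. So both sides equal $(-1)^{\dim(L\cap N'^*)}\int_{L/\!/T}g'$. ∎

**Proposition 9.** *Let $C\subset X'$ be a component of $X^{\mathsf T}$, and let $\eta\in H^*(C)$. There exist $\varpi$ and $\gamma_C$ such that, for all $\tau\in R$,*
$$\operatorname{Tr}_{\sigma,\varpi}(\tau)=\pm|W'|\,z^{\bar\gamma_C}\int_C\eta\cdot\tau|_C+\big(\text{terms }z^\beta\text{ with }\theta(\beta)>\theta(\gamma_C)\big).$$
*In K-theory, $\tau|_C$ is replaced by its Chern character, with coefficients in $\Bbbk$.*

*Proof.* **Step 1: from $T$ to $G'$.** Let $P'=P_\gamma\cap G'$, and choose a Borel subgroup $B'$ with $T\subset B'\subset P'$. Let $L_\gamma^{ss}$ be the locus of $G'$-semistable points. The quotient $L_\gamma^{ss}/P'$ is smooth. It is projective because $L_\gamma$ lies in the null cone.

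We follow Martin [Ma]. Let $\mu_{\mathbb R}$ be the real moment map of $G'$, and $T_c\subset T$ the compact torus. The Kempf–Ness theorem and the Iwasawa decomposition give
$$(T^*N')^{ss}=B'\times_{T_c}\mu_{\mathbb R}^{-1}(\theta).$$
Thus $L_\gamma^{ss}/B'$ is the transverse zero locus in $Y_\gamma$ of the off-diagonal part of $\mu_{\mathbb R}$. Its class is $\pm\prod_{\alpha\in\Phi'_+}\alpha$. Integrating over the fibres $P'/B'$ then gives
$$I_\gamma(\tau)=\pm|W'_\gamma|\int_{L_\gamma^{ss}/P'}c_{top}(\mathfrak g'^{\,\gamma>0})\,\varpi\,\tau(\sigma\hbar^\gamma\exp y).$$

On $L_\gamma$ the complex moment map takes values in $\mathfrak g'^{\,\gamma>0}$. Let $Z_\gamma\subset L_\gamma^{ss}/P'$ be its zero locus, with the natural map $f_\gamma:Z_\gamma\to X'$. Then
$$I_\gamma(\tau)=\pm|W'_\gamma|\int_{[Z_\gamma]^{vir}}f_\gamma^*\varpi\cdot\tau(\sigma\hbar^\gamma\exp y).\tag{8}$$

**Step 2: a height function.** Consider semi-invariants $h$ on $T^*N'$ of weight $k\theta$, $k>0$, that are homogeneous of degree $m$ in $N'^*$. Let $\ell(p)$ be the minimum of $m/k$ over those with $h(p)\ne0$.

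The sets $X'_{\ge c}=\{\ell\ge c\}$ are closed. The limit $\lim_{t\to\infty}t\cdot[p]$ exists in $X'$ and has the same height as $p$. So $\{\ell=c\}$ is the disjoint union of the Białynicki-Birula bundles $\operatorname{Att}(C)$ over the fixed components of height $c$.

We have
$$h(t\star p)=t^{k\theta(\gamma)-m}h(p).\tag{9}$$
Each fixed component $C$ is represented by $\star$-fixed points for some $\gamma=\gamma_C$, unique up to $W'$. By (9), its height is $\theta(\gamma_C)$.

Let $p$ represent a point of $Z_\gamma$. Then $p_0=\lim_{t\to0}t\star p$ exists. By (9), $m/k\le\theta(\gamma)$ whenever $h(p)\ne0$. Hence $\ell(p)\le\theta(\gamma)$.

Suppose equality holds. Then (9) gives $h(p)=h(p_0)$ for all $h$. So $p_0$ is semistable and $p=gp_0$ for some $g\in G'$. Since the action on the semistable locus is free and proper, $\gamma(t)g\gamma(t)^{-1}\to1$ as $t\to0$, and so $g\in P'$.

Thus the locus in $Z_\gamma$ where $\ell=\theta(\gamma)$ is the union of the fixed components of type $\gamma$. Along it, the tangent complex of $Z_\gamma$ is the nonnegative weight part of that of $X'$. So $Z_\gamma$ is smooth of expected dimension there. It is transverse to $\operatorname{Att}(C)$, whose tangent space is the nonpositive weight part.

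**Step 3: the choice of $\varpi$.** Put $c=\theta(\gamma_C)$. All strata have only even Borel–Moore homology, so $\eta\cap[\operatorname{Att}(C)]$ extends to a class on $X'_{\ge c}$. By Kirwan surjectivity for $X'$, its Poincaré dual in $X'$ is represented by some $\varpi\in\mathbb C[y]^{W'}$.

Let $\theta(\gamma)\le c$. By Step 2, $f_\gamma^*\varpi=0$ unless $\gamma\in W'\gamma_C$. In that case $f_\gamma^*\varpi$ is $\eta$ times the Thom class of $C\subset Z_\gamma$. By its definition, $I_\gamma(\tau)$ is constant on $W'$-orbits of $\gamma$. Summing (8) over the orbit gives the claim. ∎

**Proof of Theorem A.** By Proposition 8, each trace extends to a $\Bbbk[[z]]$-linear map $\widehat M\to\mathbb F[[z]]$.

Suppose $\sum_\beta z^\beta\tau^{(\beta)}=0$ in $\widehat M$, where the $\tau^{(\beta)}\in\bigoplus_j\Bbbk\tau_j$ are not all zero. Choose $\beta$ with $\tau^{(\beta)}\ne0$ and $\theta(\beta)$ minimal. Proposition 9 gives $\int_C\eta\cdot\tau^{(\beta)}|_C=0$ for all $C$ and $\eta$.

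By localization, together with Riemann–Roch in K-theory, $\tau^{(\beta)}|_X$ pairs to zero with all of $H$. This contradicts (F1). So the $\tau_j$ are independent, and (7) is an isomorphism. ∎

## 7. Abelianization and wall-crossing

We may assume that the $T$-weights of $\widetilde N$ span $\mathfrak t^*$. Otherwise $X$ is empty for every $\theta$.

Form a list of pairs $(\ell_k,\ell_k')$. Take $(\chi,\hbar\chi)$ for each weight $\chi$ of $N$ that is nontrivial on $T$, and $(\hbar\alpha,\hbar^{-1}\alpha)$ for each positive root $\alpha$. Let $\bar\ell_k$ be the common restriction of the pair to $T$. The weights of $\widetilde N$ that are nontrivial on $T$ are the $\ell_k$ and $(\ell_k')^{-1}$. With $D_k=\langle\bar\ell_k,d\rangle$, put
$$\delta=\prod_{\alpha>0}e(\alpha)e(\hbar\alpha)e(\hbar^{-1}\alpha),\qquad n_d=\prod_{D_k<0}e(\ell_k)\prod_{D_k>0}e(\ell_k'),\qquad\tilde c_d=\omega^d\prod_k\frac{(\ell'_k)_{D_k}}{(q\ell_k)_{D_k}}.$$
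Here $\omega^d=1$ in cohomology, and $\omega^d=(q/\hbar)^{\sum_{\alpha>0}\langle\alpha,d\rangle}$ in K-theory. A check on each pair of roots $\pm\alpha$ gives $\delta(x)\,c_d=\delta(q^dx)\,\tilde c_d$.

Let $\widetilde H$ be the $\mathsf T$-equivariant theory of $\widetilde N/\!/_\theta T$. This space is a smooth Lawrence toric variety times a vector space [HS]. So $\widetilde H$ is a quotient of the polynomial ring in $x$. It is free over $\Bbbk$, of rank the number of bases among the $\bar\ell_k$. In it, $n_\lambda=0$ whenever $\theta(\lambda)<0$.

Each $\delta\zeta_\nu$ is a polynomial divisible by $n_\nu$. By Proposition 4 there is therefore a well-defined map
$$j:H\to\widetilde H,\qquad\kappa(\tau)\mapsto\delta\tau .$$
This map is injective. Indeed, if $\delta\tau=0$ in $\widetilde H$, then $\Delta\tau\prod_{\alpha>0}e(\alpha)$ vanishes $T$-equivariantly on $\widetilde N^{ss}$. Integrating over the flag variety gives $\Delta\tau\in J$.

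For a polynomial $f$ put
$$\mathcal V(f)=\sum_{d\in\Lambda}z^{\bar d}\,\tilde c_d\,f(q^dx)\in\widetilde H((q^{-1}))[[z]].$$
This makes sense because $n_d$ divides $\tilde c_d$, and $n_d$ vanishes if $d$ has a $\theta$-negative layer. Formula (4), and the substitution $d\mapsto d+\lambda$, give
$$jV^\tau=\mathcal V(\delta\tau),\qquad\mathcal V\big(n_{-\lambda}f-z^{\bar\lambda}\omega^\lambda n_\lambda f(q^\lambda x)\big)=0\quad(\lambda\text{ elementary}).\tag{10}$$

**Theorem 10.** *In K-theory, the $V^\tau$ with $\tau\in R$ span a space of dimension $\mathsf b$ over $\mathbb F(q,z)$. The linear relations among them over this field do not depend on $\theta$.*

*Proof.* Let $\mathcal N$ be the quotient of $\mathbb F(q,z)[x^{\pm1}]$ by the span of the relations in (10). It does not depend on $\theta$. We bound its dimension by a window argument, as in [ŠV].

Let $\mathsf Z=\sum_k[-\frac12,\frac12]\bar\ell_k$, and let $\epsilon$ be a very general real vector. A lattice point $m$ outside $\epsilon+\mathsf Z$ lies in the interior of a facet of $\epsilon+r\mathsf Z$ for some $r>1$. The outer normal $\lambda$ of this facet is elementary.

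For a suitable monomial $f$, the relation for $\lambda$ has $x^m$ as its $\lambda$-highest term, with nonzero coefficient. Its other exponents are $m-\sum_{k\in K}\langle\bar\ell_k,\lambda\rangle\bar\ell_k$, for nonempty sets $K$ of indices with $\langle\bar\ell_k,\lambda\rangle\ne0$. Since $|r/2-1|<r/2$, these lie in the interior of $\epsilon+r\mathsf Z$.

By induction on $r$, $\mathcal N$ is spanned by the monomials in $\epsilon+\mathsf Z$. Their number is the volume of $\mathsf Z$. By unimodularity this is the number of bases, which is $\operatorname{rk}\widetilde H$.

Since $\mathcal V(f)=f+O(z)$, the map $\mathcal V$ identifies $\mathcal N$ with $\widetilde H$ after extending scalars to the fraction field of $\mathbb F((q^{-1}))[[z]]$. Hence the relations among the $V^\tau$ are those among the classes $\delta\tau\in\mathcal N$. The dimension of their span can be computed after this extension, where it is $\mathsf b$. ∎

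## 8. Proof of Theorem B

From now on we work in cohomology.

**Rationality.** Let $\bar n_\lambda$ be the product of those $\bar\ell_k$ that are nonzero on $\lambda$. Let $\Pi$ be the span of the products $\prod_{k\in K}\bar\ell_k$ for which the remaining forms span $\mathfrak t^*$. The basic theorem on central zonotopal spaces [HR, §3] states that
$$\mathbb C[x]=\Pi\oplus(\bar n_\lambda:\lambda\text{ elementary}).$$
By [HS], the quotient by this ideal is the nonequivariant limit of $\widetilde H$. Hence $\Pi\otimes\Bbbk\cong\widetilde H$.

Let $\mathcal V_0$ be the restriction of $\mathcal V$ to $\Pi\otimes\Bbbk$, viewed as an operator on $\widetilde H$. Take $d\neq0$, and let $r$ be the number of $k$ with $D_k\ne0$. Then $\tilde c_d=O(q^{-r})$, while $f(x+qd)$ has $q$-degree less than $r$ for $f\in\Pi$. Thus $\mathcal V_0=1+O(q^{-1})$.

For $f$ homogeneous in $x$, the relation in (10) has top $x$-degree part $(1-z^{\bar\lambda})\bar n_\lambda f$. Induction on degree therefore gives
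$$jV^\tau=\mathcal V_0(f_\tau)\qquad\text{with }f_\tau\in\widetilde H[q]\otimes O_{\rm reg}.$$

Consider the operator $\mathcal V_0^{-1}j\,\Psi^{-1}$. By (F3) it equals $j+O(q^{-1})$. It sends the basis $\widehat V^{\tau_i}$ of $H[q][[z]]$ to the $f_{\tau_i}$, so its $z$-coefficients are polynomial in $q$. Hence it equals $j$, and $j\widehat V^\tau=f_\tau$. Since $j$ is injective and independent of $z$ and $q$, we conclude that $\widehat V^\tau\in H[q]\otimes O_{\rm reg}$.

**Reduction modulo $\hbar$.** By Theorem A at $z=0$, the map $\kappa$ is $\Theta$ followed by the quotient $A_0\to H$. For $d\ne0$, formula (6) expresses $\Theta(\operatorname{Ind}_dR_d)$ through products of operators whose degrees are elementary and sum to zero. Modulo $\hbar$ these operators commute, so we may put a $\theta$-positive one first. Thus
$$\kappa(\operatorname{Ind}_dR_d)\subset\hbar H\qquad(d\ne0).\tag{11}$$

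By (4), $V^\tau\equiv\tau|_X$ modulo $\hbar$. By (F3), the same holds for $\widehat V^\tau$. The determinant of the $\widehat V^{\tau_j}$ in the basis $\tau_j|_X$ has degree zero, so it equals $1$. Hence the $\widehat V^{\tau_j}|_{q=\hbar}$ form a basis of $H\otimes O_{\rm reg}$. Likewise $\widehat V^1=1$.

**Generation of $M_{\rm reg}$.** Let $\lambda\ne0$ be dominant with $\bar\lambda=0$. Let $Q_\lambda$ be the subquotient of $M_{\rm reg}$ coming from $A_{\le\lambda}/A_{<\lambda}$. It is a graded quotient of $R_\lambda m_\lambda\otimes O_{\rm reg}$, so it is bounded below.

By Lemma 1, $Q_\lambda$ is spanned by products $ab$ with $a\in A_{\le\lambda'}$, $b\in A_{\le\lambda''}$ and $\bar\lambda'\in\Sigma$. The leading coefficients of $ab$ and $ba$ agree modulo $\hbar R_\lambda m_\lambda$. So $(1-z^{\bar\lambda'})ab\in\hbar Q_\lambda$. Thus $Q_\lambda=\hbar Q_\lambda$, and $Q_\lambda=0$.

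It follows that $R$ spans $M_{\rm reg}$. The same commutation argument shows that $\Theta(\mathcal I)$ vanishes in $M_{\rm reg}/\hbar$. By Proposition 4 and graded Nakayama, the $\tau_j$ generate $M_{\rm reg}$. They map to a basis of $H\otimes O_{\rm reg}$, which proves part 1.

**Comparison with stable maps.** By (11) and homogeneity, the $I$-function has the form
$$V^1=\Psi^{-1}1=1+\hbar\,\phi(z)/q+O(q^{-2})$$
for a scalar series $\phi$.

Assume $\mu$ is flat, so that $Z$ is a complete intersection. We apply Y. Zhou's quasimap wall-crossing theorem [YZ, Theorem 1.12.2], whose proof is $\mathsf T$-equivariant. For an $I$-function of this form it states that the big $J$-functions satisfy $J^{0+}(t)=J^{GW}(t+\hbar\phi)$.

Differentiating at $t=0$ and using the string equation gives $\Psi^{-1}=e^{\hbar\phi/q}\Psi_{GW}^{-1}$. Here $\Psi_{GW}$ is the Gromov–Witten fundamental solution, with the same sign convention for $z$. So at $q=\hbar$,
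$$\nabla_i=e^{-\phi}\,\nabla_i^{GW}\,e^{\phi}.$$

It remains to compute $\phi$. Let $o(d)$ be the rank of $\mathsf P-\mathsf P^d$. Let $l(d)$ be the number of level sets of $d$ on $\widehat\Omega$. The leading term of $c_d/\zeta_d$ is
$$\prod_{\chi\in\mathsf P-\mathsf P^d}\big(q\langle\chi,d\rangle\big)^{-1},$$
which has order $q^{-o(d)}$. Crawley-Boevey's criterion [CB, Theorem 1.1] says that $\mu$ is flat if and only if $o(d)\ge l(d)-1$ for all $d$.

Hence only $d=k\lambda$ contributes to $\phi$, with $k\geq 1$, $\lambda$ elementary and $\theta$-positive, and $o(\lambda)=1$. Its contribution to $\hbar\phi$ is $\pm k^{-1}z^{k\bar\lambda}\,\kappa(\operatorname{Ind}_\lambda1)$, with a sign independent of $k$.

The class $\kappa(\operatorname{Ind}_\lambda1)$ has cohomological degree two, so by (11) it is a scalar multiple of $\hbar$. It is also the class of the integral equivariant cycle $\pm\operatorname{ind}_\lambda[Z^\lambda]^{vir}$. Restricting to a fixed point shows that the scalar is an integer. Summing over $k$ gives $e^\phi=\prod_\beta(1-z^\beta)^{k_\beta}$ with $k_\beta\in\mathbb Z$. This proves part 2.

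Finally suppose the theory is good, and let $d\ne0$. Apply the goodness inequality to the indicator of each level set of $d$, taken modulo $\mathbf 1$. Adding these inequalities counts each weight of $\mathsf P-\mathsf P^d$ twice. So $o(d)\ge l(d)\ge2$. Hence $\mu$ is flat and $\phi=0$. Since $\widehat V^1=1$, part 3 follows. ∎
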